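\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\vol}{\operatorname{vol}_u}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

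\begin{document}

\title[Intermediate entropies and exponential mixing]{Semi-horseshoes and intermediate entropies of exponentially mixing diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies a $C^{1+\alpha}$ diffeomorphism of a closed manifold which mixes a smooth measure exponentially fast, with any number of zero Lyapunov exponents. We approximate the measure, in the weak$^*$ topology and in entropy, by compact sets on which an iterate is an extension of a full shift with small fibre entropy. These sets persist under $C^1$ perturbations. If the diffeomorphism is $C^\infty$, then every positive number not exceeding the entropy of the smooth measure is the entropy of an ergodic measure. Hence Katok's intermediate entropy conjecture, which is false in general by a recent result of Lin and Tian, holds in this range for all exponentially mixing $C^\infty$ diffeomorphisms.
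\end{abstract}

\maketitle

\section{\textbf{Introduction}}\label{intro}

A basic question of smooth ergodic theory is how many invariant measures and invariant sets are forced by positive entropy. For an ergodic measure with positive entropy and no zero Lyapunov exponent, the answer is given by Katok's theorem \cite{Katok80,KM95}: the measure is approximated by horseshoes of almost the same entropy. In particular, every smaller entropy is realized by an ergodic measure. Katok conjectured that every $C^2$ diffeomorphism $f$ has ergodic measures of all entropies in $[0,\htop(f))$, see \cite{Sun}. Herman asked whether positive entropy is compatible with minimality or strict ergodicity, see \cite[p.~141]{Katok80}.

Zero exponents change the picture completely. Herman \cite{Herman81} found a minimal analytic diffeomorphism with positive entropy in dimension four. Recently, Lin and Tian \cite{LT26} disproved Katok's conjecture: on every closed manifold of dimension at least three there is a $C^\infty$ diffeomorphism whose ergodic measures have exactly two different entropies. It remains to understand which properties of a system can replace hyperbolicity.

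The main positive results rely on a uniform or an algebraic structure. Quas and Soo \cite{QS16} and Burguet \cite{Burguet20} treated systems with specification-type properties. Li and Oprocha \cite{LO18} and Oprocha and Rego \cite{OR25} used global and local shadowing, and Sun \cite{Sun} used the approximate product property. Guan, Sun and Wu \cite{GSW17} and Huang, Xu and Xu \cite{HXX21} considered homogeneous and affine systems. For classes of partially hyperbolic diffeomorphisms with one-dimensional center and minimal strong foliations, see Yang and Zhang \cite{YZ20} and D\'iaz, Gelfert, Rams and Zhang \cite{DGRZ}.

In another direction, Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that a diffeomorphism which mixes a smooth measure $m$ exponentially fast is Bernoulli, with no assumption on the Lyapunov exponents. Their theorem describes the measure $m$ itself. The purpose of this paper is to show that exponential mixing also produces a large family of singular invariant measures. We prove a version of Katok's approximation theorem for $m$. For $C^\infty$ maps we deduce that every number in $(0,h_m(f)]$ is the entropy of an ergodic measure. We assume no dominated splitting, no shadowing property and no bound on the number of zero exponents. We do not obtain the value $0$ or the values above $h_m(f)$, see Remark \ref{limits}.

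Two difficulties have to be addressed. The first is that orbit segments cannot be concatenated by shadowing. Each concatenation leaves an error in the zero exponent directions, and the accumulated error may carry the orbit away from the Pesin set. We correct the error at every return, by choosing the next segment according to the current position at an exponentially small scale. The second is that these directions may contribute a little entropy to the resulting invariant set, so that the symbolic coding determines entropies only approximately. Exact values are recovered by a convexity argument on the simplex of measures of the full shift.

Several ingredients have predecessors. The comparison of exponentially close unstable discs over a finite time, combined with mixing at exponentially small scales, is due to \cite{DKRH}; we prove a rough form of it that applies to all Lipschitz graphs. Kleinbock and Margulis \cite{KM96} used exponential mixing to build Cantor sets of orbits in homogeneous spaces. A family of discs which robustly reproduces itself is the mechanism of the blenders of Bonatti and D\'iaz \cite{BD96}. The control of an orbit segment by its two ends, and the entropy count based on it, appear in the work of Hu \cite{Hu93} and of Luo and Zhao \cite{LZ22} on commuting maps. Upper semi-continuity is combined with entropy density to obtain exact entropies in \cite{LO18,Sun}.

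Section \ref{setting} contains the standing assumptions and the main results. In Section \ref{charts} we describe the returns to a Pesin set by globally defined maps. In Section \ref{returns} we use exponential mixing to select finitely many returns which can be concatenated indefinitely. The two main theorems are proved in Section \ref{proofA} and Section \ref{proofB}.

\section{\textbf{Preliminaries and statements}}\label{setting}

Let $M$ be a closed Riemannian manifold of dimension $d$ with distance $d_M$, and let $m$ be a probability measure on $M$ with a smooth positive density. We consider a map $f:M\to M$ with the following properties:
\begin{enumerate}
\item[(H1)] $f$ is a $C^{1+\alpha}$ diffeomorphism for some $0<\alpha\le 1$, and it preserves $m$;
\item[(H2)] $f$ is \textbf{exponentially mixing}: there are $k\in\N$ and $C_0,\beta>0$ such that
$$\Big|\int \varphi\cdot(\psi\circ f^n)\,dm-\int\varphi\,dm\int\psi\,dm\Big|\le C_0e^{-\beta n}\|\varphi\|_{C^k}\|\psi\|_{C^k}$$
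for all $\varphi,\psi\in C^k(M)$ and $n\ge0$.
\end{enumerate}

For a homeomorphism $T$ of a compact metric space, $\cM(T)$ denotes the set of invariant Borel probability measures with the weak$^*$ topology, and $h(T,Y)$ denotes Bowen's topological entropy of a compact subset $Y$. We write $\sigma$ for the shift on $\Sigma_N=\{1,\dots,N\}^{\Z}$. The following known facts will be used.

\begin{proposition}\label{known}
\begin{enumerate}
\item[(1)] Under (H1) and (H2) one has $h_m(f)>0$ \cite[Corollary 1.2]{DKRH}.
\item[(2)] If $\pi:(X,T)\to(\Sigma_N,\sigma)$ is a continuous surjective semiconjugacy and $\nu\in\cM(T)$, then
$$h_{\pi_*\nu}(\sigma)\le h_\nu(T)\le h_{\pi_*\nu}(\sigma)+\sup_{\omega\in\Sigma_N}h(T,\pi^{-1}(\omega)),$$
see \cite{LW77}. Every ergodic measure of $\sigma$ has an ergodic lift.
\item[(3)] If $g$ is a $C^\infty$ diffeomorphism of $M$, then $\nu\mapsto h_\nu(g)$ is upper semi-continuous on $\cM(g)$ \cite{Newhouse89}.
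\item[(4)] In $\cM(\sigma)$, the periodic measures are dense and the ergodic measures form a $G_\delta$ set \cite{Sigmund74}. Every $\mu\in\cM(\sigma)$ is the limit of ergodic measures $\mu_j$ with $h_{\mu_j}(\sigma)\to h_\mu(\sigma)$ \cite[Theorem B]{EKW94}.
\end{enumerate}
\end{proposition}

\begin{definition}
Let $g$ be a diffeomorphism of $M$. A \textbf{semi-horseshoe} of $g$ with period $n$ and $N$ symbols is a compact set $X$ with $g^n(X)=X$, together with a continuous surjection $\pi:X\to\Sigma_N$ such that $\pi\circ g^n=\sigma\circ\pi$.
\end{definition}

For $\nu\in\cM(g^n|_X)$ put $\bar\nu=\frac1n\sum_{j=0}^{n-1}g^j_*\nu$. This measure is $g$-invariant, it is ergodic whenever $\nu$ is ergodic for $g^n$, and
\begin{equation}\label{eq:average}
h_{\bar\nu}(g)=\frac1n h_\nu(g^n).
\end{equation}

Our first result is the approximation theorem. The perturbations in it are not required to preserve $m$.

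\begin{maintheorem}\label{A}
Assume that $f$ satisfies (H1) and (H2). Let $0<\gamma<h_m(f)$, and let $\cU$ be a neighborhood of $m$ in the space of probability measures on $M$. Then there are integers $n,N$ with $\log N\ge n(h_m(f)-\gamma)$ and a $C^1$ neighborhood $\cV$ of $f$, such that every $g\in\cV$ has a semi-horseshoe $(X,\pi)$ with period $n$ and $N$ symbols satisfying:
\begin{enumerate}
\item[(1)] $h(g^n,\pi^{-1}(\omega))\le n\gamma$ for every $\omega\in\Sigma_N$;
\item[(2)] $\bar\nu\in\cU$ for every $\nu\in\cM(g^n|_X)$.
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{cor}
Assume that $f$ satisfies (H1) and (H2).
\begin{enumerate}
\item[(1)] The closure of the set of entropies of ergodic measures of $f$ contains $[0,h_m(f)]$.
\item[(2)] One has $\liminf_{g\to f}\htop(g)\ge h_m(f)$ in the $C^1$ topology.
\item[(3)] No diffeomorphism sufficiently $C^1$ close to $f$ is minimal or uniquely ergodic.
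\end{enumerate}
\end{corollary}

For smooth maps, the entropies are not merely dense but fill the whole interval.

\begin{maintheorem}\label{B}
Assume that $f$ satisfies (H1) and (H2).
\begin{enumerate}
\item[(1)] If $f$ is $C^\infty$, then for every $a\in(0,h_m(f)]$ and every neighborhood $\cU$ of $m$ there is an ergodic $f$-invariant measure $\nu\in\cU$ with $h_\nu(f)=a$.
\item[(2)] For every $0<\gamma<h_m(f)/2$ there is a $C^1$ neighborhood of $f$ in which every $C^\infty$ diffeomorphism has ergodic measures of all entropies in $(\gamma,h_m(f)-\gamma)$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The map $\pi$ in Theorem \ref{A} cannot be taken to be a conjugacy. The time-$t$ map ($t>0$) of the geodesic flow of a closed hyperbolic surface is exponentially mixing (see \cite{Liverani04}), and for all but countably many $t$ it has no periodic point.
\end{remark}

\begin{remark}\label{limits}
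If $m$ has maximal entropy, then Theorem \ref{B} gives every value predicted by Katok's conjecture except $0$. We do not know whether (H1) and (H2) imply the existence of a measure of zero entropy, and we make no claim about the values between $h_m(f)$ and $\htop(f)$. The $C^\infty$ assumption is used only through Proposition \ref{known}(3), and it may be replaced by the upper semi-continuity of the entropy function.
\end{remark}

\section{\textbf{Lyapunov charts}}\label{charts}

From now until the end of the proof of Theorem \ref{A}, we fix $\gamma$ and $\cU$ as in its statement and write $h=h_m(f)$. The measure $m$ is ergodic by (H2). Since $h>0$, Ruelle's inequality for $f$ and $f^{-1}$ shows that there are both positive and negative Lyapunov exponents. Let $T_xM=E^u(x)\oplus E^{cs}(x)$ be the Oseledets splitting corresponding to the positive and the non-positive exponents, and let $u=\dim E^u$.

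Choose $\lambda>0$ such that $2\lambda$ is smaller than every positive exponent. Then choose $\varepsilon>0$ and $\kappa>0$ with
\begin{equation}\label{eq:eps}
\varepsilon<\min\Big\{\frac{\lambda}{4},\ \frac{\gamma}{100d},\ \frac{\beta}{23(2k+d)}\Big\},
\end{equation}
\begin{equation}\label{eq:kappa}
e^{2\lambda}-\kappa\ge e^{\lambda},\qquad e^{\varepsilon}+2\kappa\le e^{2\varepsilon},\qquad d\kappa\le\frac12 .
\end{equation}
Write $z=(z^u,z^{cs})\in\R^d=\R^u\times\R^{d-u}$ and $|z|=\max\{|z^u|,|z^{cs}|\}$, where both factors carry the Euclidean norm. The closed ball of this norm with center $z$ and radius $s$ is denoted by $Q(z,s)$, and $\dist$ refers to the same norm.

\subsection{Compositions of nearly linear maps}

\begin{definition}
A \textbf{step} is a map $F=(A\oplus B)+R:\R^d\to\R^d$, where $A$ and $B$ are linear maps of $\R^u$ and $\R^{d-u}$ with
$$\|A^{-1}\|\le e^{-2\lambda},\qquad\|B\|\le e^{\varepsilon},$$
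and $\Lip(R)\le\kappa$. A \textbf{chain} of length $n$ is a sequence of steps $F_j=(A_j\oplus B_j)+R_j$, $0\le j<n$, with $\sum_j\Lip(R_j)\le\kappa$.
\end{definition}

A vector $\Delta\in\R^d$ is called \textbf{horizontal} if $|\Delta^{cs}|\le|\Delta^u|$. The next lemma is the cone estimate used in \cite[Section 7]{Hu93} and \cite[Corollary 4.3 and Lemma 5.3]{LZ22}.

\begin{lemma}\label{ends}
Let $F_0,\dots,F_{n-1}$ be steps. Let $z_{j+1}=F_j(z_j)$ and $w_{j+1}=F_j(w_j)$, and put $\Delta_j=w_j-z_j$.
\begin{enumerate}
\item[(1)] If $\Delta_j$ is horizontal, then so is $\Delta_n$, and $|\Delta_n|\ge e^{\lambda(n-j)}|\Delta_j|$.
\item[(2)] If $\Delta_j$ is not horizontal, then $|\Delta_j|\le e^{2\varepsilon j}|\Delta_0|$.
\end{enumerate}
In particular,
\begin{equation}\label{eq:ends}
|\Delta_j|\le\max\{e^{2\varepsilon n}|\Delta_0|,\ |\Delta_n|\}\qquad(0\le j\le n).
\end{equation}
\end{lemma}

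\begin{proof}
By \eqref{eq:kappa} we always have $|\Delta_{j+1}^{cs}|\le e^{2\varepsilon}|\Delta_j|$. If $\Delta_j$ is horizontal, then
$$|\Delta^u_{j+1}|\ge(e^{2\lambda}-\kappa)|\Delta_j|\ge e^\lambda|\Delta_j|\ge|\Delta_{j+1}^{cs}|,$$
and (1) follows by induction. If $\Delta_j$ is not horizontal, the same inequality shows that no earlier $\Delta_i$ is horizontal. Thus $|\Delta_{i+1}|=|\Delta_{i+1}^{cs}|\le e^{2\varepsilon}|\Delta_i|$ for $i<j$, which gives (2).
\end{proof}

A \textbf{$u$-graph} is the graph of a $\frac12$-Lipschitz map from the whole of $\R^u$ to $\R^{d-u}$. For a Borel subset $E$ of a $u$-graph, $\vol(E)$ denotes the Lebesgue measure of its projection to $\R^u$.

\begin{lemma}\label{graphs}
Let $\Phi=F_{n-1}\circ\cdots\circ F_0$ be the composition of a chain, let $J=\prod_j|\det A_j|$, and let $D$ be a $u$-graph.
\begin{enumerate}
\item[(1)] $\Phi$ maps $D$ homeomorphically onto a $u$-graph, and for every Borel set $E\subset D$,
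$$\tfrac12J\vol(E)\le\vol(\Phi(E))\le2J\vol(E).$$
\item[(2)] If $D$ meets $Q(z,s)$, then $\Phi(D)$ meets $Q(\Phi(z),3e^{2\varepsilon n}s)$. Moreover, for $w\in D$ and $t=|(\Phi(w)-\Phi(z))^u|$ we have
$$|w-z|\le3s+e^{-\lambda n}t,\qquad|\Phi(w)-\Phi(z)|\le3e^{2\varepsilon n}s+t.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa_j=\Lip(R_j)$, and apply $F_j$ to the graph of a $\frac12$-Lipschitz map $\psi$. The $u$-component of $F_j(v,\psi(v))$ has the form $A_j(v+\eta(v))$ with $\Lip(\eta)\le\kappa_j$. It is therefore a homeomorphism of $\R^u$, and it multiplies Lebesgue measure by a factor between $(1-\kappa_j)^u|\det A_j|$ and $(1+\kappa_j)^u|\det A_j|$. If $\Delta$ is the difference of two points of the graph and $\Delta'$ is the difference of their images, then
$$|(\Delta')^{cs}|\le\Big(\frac{e^\varepsilon}{2}+\kappa\Big)|\Delta|\le\frac{e^\lambda}{2}|\Delta|\le\frac12|(\Delta')^u|.$$
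So the image is a $u$-graph. Since $\prod_j(1-\kappa_j)^u\ge1-u\kappa\ge\frac12$ and $\prod_j(1+\kappa_j)^u\le e^{u\kappa}\le2$, we obtain (1).

For (2), take $p\in D\cap Q(z,s)$, and let $z_*\in D$ be the point with $\Phi(z_*)^u=\Phi(z)^u$. Put $\Delta_0=z_*-z$ and $\Delta_n=\Phi(z_*)-\Phi(z)$. Since $\Delta_n^u=0$, the vector $\Delta_n$ is either zero or not horizontal. Hence $|\Delta_n|\le e^{2\varepsilon n}|\Delta_0|$ by Lemma \ref{ends}(2). If $\Delta_0$ is horizontal, then Lemma \ref{ends}(1) forces $\Delta_0=0$. Otherwise
$$|\Delta_0|=|z_*^{cs}-z^{cs}|\le\tfrac12|z_*^u-p^u|+s\le\tfrac12(|\Delta_0|+s)+s.$$
In both cases $|\Delta_0|\le3s$ and $|\Delta_n|\le3e^{2\varepsilon n}s$. Finally, for $w\in D$ the vector $w-z_*$ is horizontal, so $|\Phi(w)-\Phi(z_*)|=t$ and $|w-z_*|\le e^{-\lambda n}t$. The triangle inequality completes the proof.
\end{proof}

\subsection{Returns to a Pesin set}

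Consider the Lyapunov norms given by
\begin{align*}
|v|_x^2&=\sum_{j\ge0}e^{4\lambda j}\|Df_x^{-j}v\|^2\quad\text{for }v\in E^u(x),\\
|v|_x^2&=\sum_{j\ge0}e^{-2\varepsilon j}\|Df_x^{j}v\|^2\quad\text{for }v\in E^{cs}(x).
\end{align*}
Choose measurably a linear map $\Lambda_x:\R^d\to T_xM$ which sends $\R^u$ and $\R^{d-u}$ isometrically onto $E^u(x)$ and $E^{cs}(x)$ with these norms. The Oseledets--Pesin reduction and the tempering lemma (see \cite[Section S.2]{KM95} or \cite[Chapter 3]{BP07}) give an invariant Borel set $\Gamma$ of full measure and a measurable function $\ell:\Gamma\to[1,\infty)$ such that, for $x\in\Gamma$,
\begin{equation}\label{eq:pesin}
\|\Lambda_x\|\le2,\qquad\|\Lambda_x^{-1}\|\le\ell(x),\qquad\ell(f^{\pm1}x)\le e^{\alpha\varepsilon}\ell(x),
\end{equation}
and $L_x:=\Lambda_{fx}^{-1}Df_x\Lambda_x=A_x\oplus B_x$ with $\|A_x^{-1}\|\le e^{-2\lambda}$ and $\|B_x\|\le e^\varepsilon$.

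By Lusin's theorem there are a number $\ell_0$ and a compact set $P_0\subset\Gamma$ of positive measure on which $\ell\le\ell_0$ and $x\mapsto\Lambda_x$ is continuous. Fix $x_*$ in the support of $m|_{P_0}$. We use $\exp_{x_*}\circ\Lambda_{x_*}$ to \emph{identify} a neighborhood $O$ of $x_*$ with a small open ball about the origin of $\R^d$. There is $K\ge2$ such that
$$K^{-1}|z-w|\le d_M(z,w)\le K|z-w|,\qquad K^{-1}\le\frac{dm}{d\Leb}\le K\qquad\text{on }O.$$
In these coordinates $\Lambda_x$ is a matrix for $x\in P_0\cap O$, and it tends to the identity as $x\to x_*$. By \eqref{eq:pesin}, the norms of $L_x$ and $L_{f^{-1}x}$ are bounded on $P_0$. We may therefore intersect $P_0$ with a small closed ball about $x_*$ to obtain a compact set $P\subset O$ with $m(P)>0$ and
\begin{equation}\label{eq:P}
\|L_x\Lambda_x^{-1}-L_x\|\le\frac\kappa8,\qquad\|\Lambda_xL_{f^{-1}x}-L_{f^{-1}x}\|\le\frac\kappa8\qquad(x\in P).
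\end{equation}

In what follows $n$ is a sufficiently large integer and
$$\theta=e^{-\varepsilon n}.$$
The letters $C$ and $c$ denote positive constants independent of $n$, and $o(\cdot)$ refers to $n\to\infty$. Any such constant is absorbed by one power of $\theta$. Note also that $e^{-\lambda n}\le\theta^4$. For a diffeomorphism $g$ define the compact sets
$$B_g(x,s)=\{z\in M:\ d_M(g^jz,f^jx)\le s\ \text{ for }0\le j\le n\}.$$

\begin{proposition}\label{models}
For every large $n$ there is a $C^1$ neighborhood $\cV_n$ of $f$ with the following property. For $x\in P\cap f^{-n}P$ and $g\in\cV_n$ there is a chain of length $n$ whose composition $\Phi_{x,g}$ satisfies:
\begin{enumerate}
\item[(1)] if $z\in B_g(x,\theta^4)$, then $z,g^nz\in O$ and $\Phi_{x,g}(z)=g^nz$;
\item[(2)] if $\theta^{30}\le s\le\theta^5$, $|z-x|\le s$ and $|\Phi_{x,g}(z)-f^nx|\le s$, then $z\in B_g(x,\theta^{-3}s)$ and $\Phi_{x,g}(z)=g^nz$;
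\item[(3)] for every $z\in\R^d$, $\Phi_{x,g}(z)\to\Phi_{x,f}(z)$ as $g\to f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define charts along the orbit of $x$ by
$$\Psi_0(v)=x+v,\qquad\Psi_j=\exp_{f^jx}\circ\Lambda_{f^jx}\quad(0<j<n),\qquad\Psi_n(v)=f^nx+v.$$
Put $L_j=L_{f^jx}$ and $f_j=\Psi_{j+1}^{-1}\circ f\circ\Psi_j$ on $Q(0,\theta^2)$. By \eqref{eq:pesin} we have $\ell(f^jx)\le\ell_0\theta^{-\alpha}$ for $0\le j\le n$. Since $Df$ is $\alpha$-H\"older, it follows that
$$\|Df_j(v)-Df_j(0)\|\le C\theta^{-\alpha}\theta^{2\alpha}\qquad(v\in Q(0,\theta^2)).$$
Moreover $Df_j(0)=L_j$ for $0<j<n-1$, while $Df_0(0)=L_0\Lambda_x^{-1}$ and $Df_{n-1}(0)=\Lambda_{f^nx}L_{n-1}$. By \eqref{eq:P},
$$\sum_{j=0}^{n-1}\sup_{Q(0,\theta^2)}\|Df_j-L_j\|\le\frac\kappa4+Cn\theta^\alpha\le\frac\kappa2.$$
For fixed $n$, the charts, their inverses and the maps $L_j$ are bounded uniformly in $x$. So if $g$ is $C^1$ close enough to $f$, the maps $g_j=\Psi_{j+1}^{-1}\circ g\circ\Psi_j$ are defined on $Q(0,\theta^2)$ and the corresponding sum is at most $\kappa$.

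Let $\Pi:\R^d\to Q(0,\theta^2)$ be the product of the nearest point retractions of the two factors, which is $1$-Lipschitz. Then
$$F_j=L_j+(g_j-L_j)\circ\Pi\qquad(0\le j<n)$$
is a chain, and $F_j=g_j$ on $Q(0,\theta^2)$. Set
$$\Phi_{x,g}(z)=f^nx+F_{n-1}\circ\cdots\circ F_0(z-x).$$
This is again the composition of a chain, as the two translations can be included in the first and the last step. As $g\to f$, each $F_j$ converges uniformly to the corresponding map for $f$, which is Lipschitz and fixes $0$. This proves (3). It also allows us to choose $\cV_n$ so small that the points $o_0=0$, $o_{j+1}=F_j(o_j)$ satisfy $|o_j|\le\theta^{30}$.

If $z\in B_g(x,\theta^4)$, then $|\Psi_j^{-1}(g^jz)|\le C\theta^{-1}\theta^4\le\theta^2$ for $0\le j\le n$, and (1) follows.

For (2), let $v_0=z-x$ and $v_{j+1}=F_j(v_j)$. By \eqref{eq:ends},
$$|v_j-o_j|\le\max\{\theta^{-2}s,\ 2s\},\qquad\text{so}\qquad|v_j|\le2\theta^{-2}s\le\theta^2.$$
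Hence $\Psi_j(v_j)=g^jz$ for all $j$, and $d_M(g^jz,f^jx)\le K|v_j|\le\theta^{-3}s$.
\end{proof}

We abbreviate $\Phi_{x,f}$ to $\Phi_x$, and write $J_x$ for the number $J$ of Lemma \ref{graphs} associated with this chain.

\section{\textbf{Returns at exponentially small scales}}\label{returns}

This section concerns only the map $f$. We work with the two scales
$$\rho=\theta^{20},\qquad\tau=\theta^{23}.$$
A position known to precision $\tau$ before a return is still known to precision better than $\rho$ after it. Exponential mixing lets us choose where to land at scale $\rho$, starting from a ball of radius $\tau$.

\subsection{Typical returns}

Choose continuous functions $\varphi_1,\dots,\varphi_q$ and $\zeta>0$ such that $\cU$ contains every probability measure $\nu$ with $|\int\varphi_i\,d\nu-\int\varphi_i\,dm|\le2\zeta$ for all $i$. Let $\xi$ be the partition of $M$ into the top-dimensional simplices of a smooth triangulation, with common faces assigned arbitrarily. We take the triangulation so fine that $h_m(f,\xi)>h-\gamma/4$. If $\partial\xi$ is its codimension one skeleton, then the $t$-neighborhood of $\partial\xi$ has measure at most $Ct$. Put $\xi^n=\bigvee_{j=0}^{n-1}f^{-j}\xi$.

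Let $G$ be the set of points $x\in P\cap f^{-n}P$ such that
\begin{enumerate}
\item[(G1)] $m(\xi^n(x))\le e^{-n(h-\gamma/4)}$;
\item[(G2)] $d_M(f^jx,\partial\xi)>\theta$ for $0\le j<n$;
\item[(G3)] $\big|\frac1n\sum_{j=0}^{n-1}\varphi_i(f^jx)-\int\varphi_i\,dm\big|\le\zeta$ for $1\le i\le q$.
\end{enumerate}
By the Shannon--McMillan--Breiman theorem, the fact that $n\theta\to0$, and the ergodic theorem, we have
\begin{equation}\label{eq:G}
m\big((P\cap f^{-n}P)\setminus G\big)=o(1).
\end{equation}
Since Riemannian balls are connected, (G2) implies that
\begin{equation}\label{eq:atom}
B_f(x,\theta)\subset\xi^n(x)\qquad(x\in G).
\end{equation}

Fix a smooth function $\chi:\R^d\to[0,1]$ which equals $1$ on $Q(0,\frac12)$ and vanishes outside $Q(0,1)$. For $\dist(y,P)\le\theta$ and $\tau\le s\le\rho$, put $\chi_{y,s}(z)=\chi((z-y)/s)$ and regard it as a function on $M$. Then $\|\chi_{y,s}\|_{C^k}\le Cs^{-k}$ and $cs^d\le\int\chi_{y,s}\,dm\le Cs^d$. If $\|\psi\|_{C^k}\le C\rho^{-k}$, then (H2) and \eqref{eq:eps} give
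\begin{equation}\label{eq:mix}
\Big|\int\chi_{y,s}\cdot(\psi\circ f^n)\,dm-\int\chi_{y,s}\,dm\int\psi\,dm\Big|\le Ce^{-\beta n}\tau^{-2k}=o(\tau^d),
\end{equation}
uniformly in $y$ and $s$.

\begin{lemma}\label{W}
There is $c_0>0$, independent of $n$, such that the set
$$W=\{y\in P:\ \Leb(G\cap Q(y,\rho))\ge c_0\rho^d\}$$
satisfies $m(P\setminus W)=o(1)$.
\end{lemma}

\begin{proof}
For a bounded measurable function $\varphi$ and $y\in P$, let
$$S\varphi(y)=\frac{\int\chi_{y,\rho}\,\varphi\,dm}{\int\chi_{y,\rho}\,dm}.$$
Fubini's theorem gives
\begin{equation}\label{eq:S}
\int_P|S\varphi|\,dm\le C\int|\varphi|\,dm.
\end{equation}
For a fixed smooth function $\psi$, \eqref{eq:mix} shows that $S(\psi\circ f^n)\to\int\psi\,dm$ uniformly on $P$. Approximate $1_P$ in $L^1(m)$ by smooth functions. By \eqref{eq:S} and the invariance of $m$, we obtain $S(1_P\circ f^n)\to m(P)$ in $L^1(m|_P)$. By the Lebesgue density theorem, $S(1_{M\setminus P})\to0$ in $L^1(m|_P)$. Now
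$$1_G\ge1_P\circ f^n-1_{M\setminus P}-1_{(P\cap f^{-n}P)\setminus G}.$$
Together with \eqref{eq:G} and \eqref{eq:S}, this yields $S(1_G)\ge m(P)/2$ outside a subset of $P$ of measure $o(1)$. At every point $y$ where this inequality holds, $\Leb(G\cap Q(y,\rho))\ge c\rho^d$.
\end{proof}

The landing points to be avoided form the set
$$Z=\{z\in\R^d:\ \dist(z,P)\le\theta^{12},\ \dist(z,W)\ge\rho\}.$$

\begin{lemma}\label{Z}
Uniformly for $\dist(p,P)\le\theta$, we have
$$\Leb(Q(p,\tau)\cap f^{-n}Z)=o(\tau^d).$$
\end{lemma}

\begin{proof}
The open $\rho$-neighborhood of $Z$ is disjoint from $W$ and lies within distance $2\theta^{12}$ of $P$. As $P$ is compact, Lemma \ref{W} shows that this neighborhood has measure $o(1)$. Mollify the indicator function of the $\rho/2$-neighborhood of $Z$ at scale $\rho/4$. This gives a smooth function $\psi\ge1_Z$ with $\int\psi\,dm=o(1)$ and $\|\psi\|_{C^k}\le C\rho^{-k}$. By \eqref{eq:mix},
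$$\Leb(Q(p,\tau)\cap f^{-n}Z)\le K\int\chi_{p,2\tau}\cdot(\psi\circ f^n)\,dm=o(\tau^d),$$
as required.
\end{proof}

\subsection{Returns along an arbitrary graph}

A given $u$-graph may be disjoint from $G$, even if it passes through a point of $W$. We show that it nevertheless contains many points of the open set
$$G^*=\{z\in M:\ \text{there is }x\in G\text{ with }d_M(f^jz,f^jx)<\theta^{13}\text{ for }0\le j\le n\}.$$

\begin{lemma}\label{every}
There is $c_1>0$, independent of $n$, such that if $y\in W$ and a $u$-graph $D$ meets $Q(y,3\rho)$, then
$$\vol\big(D\cap G^*\cap Q(y,14\rho)\big)\ge c_1\rho^u.$$
\end{lemma}

\begin{proof}
By Fubini's theorem there is a translate $D'$ of $\R^u\times\{0\}$ such that the set $E=G\cap Q(y,\rho)\cap D'$ satisfies $\vol(E)\ge c\rho^u$. Put $r=\theta^{17}$, and for $x\in E$ define
\begin{align*}
I(x)&=\{w\in D:\ |(\Phi_x(w)-f^nx)^u|\le r\},\\
I'(x)&=\{w\in D':\ |(\Phi_x(w)-f^nx)^u|\le4r\}.
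\end{align*}
Let $b_u$ be the volume of the unit ball of $\R^u$. By Lemma \ref{graphs}(1),
\begin{equation}\label{eq:compare}
\vol(I(x))\ge\frac{b_ur^u}{2J_x}>0,\qquad\vol(I'(x))\le\frac{2b_u(4r)^u}{J_x}\le4^{u+1}\vol(I(x)).
\end{equation}
The graph $D$ meets $Q(x,4\rho)$, and $\Phi_x(x)=f^nx$. For $w\in I(x)$, Lemma \ref{graphs}(2) therefore gives
$$|w-x|\le12\rho+\theta^4r\le13\rho,\qquad|\Phi_x(w)-f^nx|\le12\theta^{-2}\rho+r\le2r.$$
Applying Proposition \ref{models}(2) with $s=2r$, we get
\begin{equation}\label{eq:I}
w\in B_f(x,2\theta^{14}),\qquad|f^nw-f^nx|\le2r\qquad(w\in I(x)).
\end{equation}
In particular $I(x)\subset D\cap G^*\cap Q(y,14\rho)$.

Let $E_0$ be a maximal subset of $E$ such that the sets $I(x)$, $x\in E_0$, are pairwise disjoint. It is countable, since these sets have positive measure. For every $x'\in E$ there is $x\in E_0$ with $I(x)\cap I(x')\ne\varnothing$. By \eqref{eq:I}, we then have $x'\in B_f(x,4\theta^{14})$ and $|f^nx'-f^nx|\le4r$. Proposition \ref{models}(1) gives $\Phi_x(x')=f^nx'$, so $x'\in I'(x)$. Thus the sets $I'(x)$, $x\in E_0$, cover $E$, and by \eqref{eq:compare},
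$$c\rho^u\le\sum_{x\in E_0}\vol(I'(x))\le4^{u+1}\vol\Big(\bigcup_{x\in E_0}I(x)\Big).$$
This proves the lemma.
\end{proof}

Fix a maximal $\tau$-separated set $\cN\subset\R^d$, so that the balls $Q(p,\tau)$, $p\in\cN$, cover $\R^d$.

\begin{lemma}\label{rich}
There is $c_2>0$, independent of $n$, such that the set
$$\cR=\{p\in\cN:\ \Leb(G^*\cap Q(p,\tau))\ge c_2\tau^d\}$$
has the following property. If $y\in W$ and a $u$-graph $D$ meets $Q(y,2\rho)$, then $D$ meets $Q(p,2\tau)$ for some $p\in\cR\cap Q(y,15\rho)$.
\end{lemma}

\begin{proof}
For $t\in\R^{d-u}$ with $|t|\le\tau$, the translate $D+(0,t)$ is a $u$-graph which meets $Q(y,3\rho)$. Let $V$ be the part of the union of these translates lying in $Q(y,14\rho)$. By Lemma \ref{every} and Fubini's theorem,
$$\Leb(V\cap G^*)\ge c\rho^u\tau^{d-u}.$$
Consider the points $p\in\cN$ for which $Q(p,\tau)$ meets $V$. Each of them belongs to $Q(y,15\rho)$, and $D$ meets $Q(p,2\tau)$. The balls $Q(p,\tau/3)$ are pairwise disjoint. They lie over a ball of radius $16\rho$ in $\R^u$, inside the union of the translates $D+(0,t)$ with $|t|\le4\tau$. Comparing volumes, we see that there are at most $C(\rho/\tau)^u$ such points. One of them satisfies $\Leb(G^*\cap Q(p,\tau))\ge c\tau^d$.
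\end{proof}

Every point of $\cR$ is within distance $K\theta^{13}+\tau\le\theta$ of $P$. Consequently
\begin{equation}\label{eq:cardR}
\#\cR\le C\tau^{-d}\le\theta^{-24d}.
\end{equation}

\subsection{A finite family of returns}

Put $N=\lceil e^{n(h-\gamma)}\rceil$.

\begin{proposition}\label{family}
For every large $n$, the atoms of $\xi^n$ can be colored with the colors $1,\dots,N$ in such a way that the following holds. For each $p\in\cR$ and each $1\le i\le N$ there are points $z_{p,i}\in Q(p,\tau)$, $x_{p,i}\in G$ and $y_{p,i}\in W$ such that
\begin{equation}\label{eq:family}
z_{p,i}\in B_f(x_{p,i},\theta^{13}),\qquad|f^nz_{p,i}-y_{p,i}|<\rho,
\end{equation}
and the atom $\xi^n(x_{p,i})$ has color $i$.
\end{proposition}

\begin{proof}
For $p\in\cR$ let $Y_p=(G^*\cap Q(p,\tau))\setminus f^{-n}Z$. By the definition of $\cR$ and Lemma \ref{Z}, we have $m(Y_p)\ge c\tau^d\ge\theta^{24d}$.

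Let $z\in Y_p$, and choose $x\in G$ with $z\in B_f(x,\theta^{13})$. Then $\dist(f^nz,P)\le K\theta^{13}\le\theta^{12}$. As $f^nz\notin Z$, there is $y\in W$ with $|f^nz-y|<\rho$. Moreover $\xi^n(z)=\xi^n(x)$ by \eqref{eq:atom}. It is thus enough to find a coloring such that every $Y_p$ meets atoms of all colors.

By (G1), each atom which meets $Y_p$ has measure at most $e^{-n(h-\gamma/4)}$. By \eqref{eq:eps}, the number of these atoms is at least
$$\theta^{24d}e^{n(h-\gamma/4)}\ge e^{n(h-\gamma/2)}\ge\tfrac12Ne^{n\gamma/2}.$$
Color the atoms independently and uniformly at random. By \eqref{eq:cardR}, the probability that some $Y_p$ misses some color is at most
$$\theta^{-24d}N\exp\big(-\tfrac12e^{n\gamma/2}\big).$$
This is less than $1$ for large $n$.
\end{proof}

\section{\textbf{Proof of Theorem \ref{A}}}\label{proofA}

Fix $n$ so large that the results of Sections \ref{charts} and \ref{returns} hold, that $W\neq\varnothing$, that $\theta\le(100K)^{-1}$, and that $|\varphi_i(z)-\varphi_i(w)|\le\zeta$ for all $i$ whenever $d_M(z,w)\le\theta^9$. There are only finitely many pairs $(p,i)$ in Proposition \ref{family}. By Proposition \ref{models}(1) and (3), there is a $C^1$ neighborhood $\cV\subset\cV_n$ of $f$ such that
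\begin{equation}\label{eq:V}
|\Phi_{x_{p,i},g}(z_{p,i})-f^nz_{p,i}|\le\frac\rho2
\end{equation}
for all $g\in\cV$ and all $(p,i)$. Fix $g\in\cV$.

\subsection{Construction of the semi-horseshoe}

Define compact sets
$$X_{p,i}=B_g(x_{p,i},\theta^9),\qquad X_i=\bigcup_{p\in\cR}X_{p,i},\qquad X=\bigcap_{l\in\Z}g^{-ln}(X_1\cup\cdots\cup X_N).$$
If $X_{p,i}$ meets $X_{p',i'}$, then $x_{p',i'}\in B_f(x_{p,i},2\theta^9)$. By \eqref{eq:atom} these two points lie in the same atom of $\xi^n$, so $i=i'$. Hence $X_1,\dots,X_N$ are pairwise disjoint. The rule
$$\pi(w)_l=i\quad\text{if and only if}\quad g^{ln}w\in X_i$$
therefore defines a continuous map $\pi:X\to\Sigma_N$ with $\pi\circ g^n=\sigma\circ\pi$.

\begin{lemma}\label{onto}
The map $\pi$ is surjective.
\end{lemma}

\begin{proof}
By compactness it suffices to find, for every finite word $i_0,\dots,i_{L-1}$, a point $w_0$ with $g^{ln}w_0\in X_{i_l}$ for $0\le l<L$.

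We first construct points $y_l\in W$ and $u$-graphs $D_l$ meeting $Q(y_l,2\rho)$, for $0\le l\le L$. Take any $y_0\in W$ and any $u$-graph $D_0$ through it. Suppose that $y_l$ and $D_l$ are given, with $l<L$. By Lemma \ref{rich} there is $p_l\in\cR\cap Q(y_l,15\rho)$ such that $D_l$ meets $Q(p_l,2\tau)$. Put
$$z_l=z_{p_l,i_l},\quad x_l=x_{p_l,i_l},\quad y_{l+1}=y_{p_l,i_l},\quad\Phi_l=\Phi_{x_l,g},\quad D_{l+1}=\Phi_l(D_l).$$
By \eqref{eq:family} and \eqref{eq:V},
\begin{equation}\label{eq:land}
|\Phi_l(z_l)-y_{l+1}|\le\tfrac32\rho.
\end{equation}
The graph $D_l$ meets $Q(z_l,3\tau)$. By Lemma \ref{graphs}, $D_{l+1}$ is a $u$-graph which has a point within distance $9\theta^{-2}\tau=9\theta\rho\le\rho/2$ of $\Phi_l(z_l)$. So it meets $Q(y_{l+1},2\rho)$, and the construction continues.

Now take $w_L\in D_L\cap Q(y_L,2\rho)$, and define $w_l\in D_l$ by $\Phi_l(w_l)=w_{l+1}$. We \textbf{claim} that
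$$|w_l-y_l|\le16\rho\qquad(0\le l\le L).$$
This is true for $l=L$. If it is true for $l+1$, then $|\Phi_l(w_l)-\Phi_l(z_l)|\le18\rho$ by \eqref{eq:land}. Lemma \ref{graphs}(2) gives
\begin{equation}\label{eq:wz}
|w_l-z_l|\le9\tau+18\theta^4\rho\le10\tau.
\end{equation}
Hence $|w_l-y_l|\le10\tau+\tau+15\rho\le16\rho$, which proves the claim.

From the claim, \eqref{eq:wz} and \eqref{eq:family} we obtain, for $0\le l<L$,
$$|w_l-x_l|\le10\tau+K\theta^{13}\le\theta^{12},\qquad|\Phi_l(w_l)-f^nx_l|\le17\rho+K\theta^{13}\le\theta^{12}.$$
By Proposition \ref{models}(2), $w_l\in B_g(x_l,\theta^9)\subset X_{i_l}$ and $g^nw_l=w_{l+1}$. Thus $w_0$ is the required point.
\end{proof}

So $(X,\pi)$ is a semi-horseshoe of $g$ with period $n$ and $N$ symbols, and $\log N\ge n(h-\gamma)$.

\subsection{Entropy of the fibres and invariant measures}

\begin{proof}[Proof of Theorem \ref{A}]
It remains to verify (1) and (2). Fix $\omega\in\Sigma_N$, $0<t<1$ and $L\in\N$. For each $w\in\pi^{-1}(\omega)$ choose $p_0,\dots,p_{L-1}\in\cR$ with $g^{ln}w\in X_{p_l,\omega_l}$. By \eqref{eq:cardR}, this divides $\pi^{-1}(\omega)$ into at most $\theta^{-24dL}$ classes.

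Let $w$ and $w'$ belong to the same class. By Proposition \ref{models}(1), their first $L$ iterates under $g^n$ are computed by one and the same sequence of $Ln$ steps. Hence \eqref{eq:ends} gives
$$|g^{ln}w-g^{ln}w'|\le\max\{\theta^{-2L}|w-w'|,\ |g^{Ln}w-g^{Ln}w'|\}\qquad(0\le l\le L).$$
Partition $O$ into at most $C(t\theta^{2L})^{-d}$ sets of diameter at most $t\theta^{2L}$, and also into at most $Ct^{-d}$ sets of diameter at most $t$. Subdivide each class according to the position of $w$ in the first partition and of $g^{Ln}w$ in the second. Two points of the same piece stay within distance $t$ of each other for $L$ iterates of $g^n$. The total number of pieces is at most $Ct^{-2d}\theta^{-26dL}$, with $C$ independent of $t$ and $L$. Therefore
$$h(g^n,\pi^{-1}(\omega))\le26d\varepsilon n\le n\gamma,$$
which is (1).

By (G3) and the choice of $n$, every $w\in X$ satisfies
$$\Big|\frac1n\sum_{j=0}^{n-1}\varphi_i(g^jw)-\int\varphi_i\,dm\Big|\le2\zeta\qquad(1\le i\le q).$$
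Integrating with respect to $\nu\in\cM(g^n|_X)$, we find that $\bar\nu\in\cU$. This is (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{A} with $0<\gamma<h_m(f)/2$, and let $g\in\cV$. For $0\le a\le h_m(f)-\gamma$, take a Bernoulli measure on $\Sigma_N$ with entropy $na$ and an ergodic lift $\nu$ of it. By Proposition \ref{known}(2) and \eqref{eq:average}, the ergodic measure $\bar\nu$ has entropy in $[a,a+\gamma]$. Since $\gamma$ can be taken arbitrarily small, this proves (1) and (2). The choices $a=0$ and $a=h_m(f)-\gamma$ show that $g$ is not uniquely ergodic. If $g$ were minimal, every point of $M$ would be recurrent under $g^n$. Every point of $\Sigma_N$ would then be recurrent, which is false because $N\ge2$.
\end{proof}

\section{\textbf{Proof of Theorem \ref{B}}}\label{proofB}

\subsection{Entropies in an extension of a full shift}

The following statement does not use any smooth structure.

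\begin{proposition}\label{exact}
Let $T$ be a homeomorphism of a compact metric space $X$ whose entropy function is upper semi-continuous. Let $\pi:(X,T)\to(\Sigma_N,\sigma)$ be a continuous surjective semiconjugacy, and assume that for some $b\ge0$,
$$h_\nu(T)\le h_{\pi_*\nu}(\sigma)+b\qquad\text{for all }\nu\in\cM(T).$$
Then every $a\in(b,\log N)$ is the entropy of an ergodic measure of $T$.
\end{proposition}

Fix such a number $a$. For $\mu\in\cM(\sigma)$ define
$$H(\mu)=\max\{h_\nu(T):\ \nu\in\cM(T),\ \pi_*\nu=\mu\}.$$
The maximum exists, because the lifts of $\mu$ form a nonempty compact set. Clearly
\begin{equation}\label{eq:H}
h_\mu(\sigma)\le H(\mu)\le h_\mu(\sigma)+b.
\end{equation}

\begin{lemma}\label{Hlemma}
The function $H$ is upper semi-continuous and convex. If $\mu$ is ergodic, then $H(\mu)$ is the entropy of an ergodic lift of $\mu$.
\end{lemma}

\begin{proof}
If $\mu_j\to\mu$ and $\nu_j$ is a lift of $\mu_j$ with entropy $H(\mu_j)$, then every accumulation point of $(\nu_j)$ is a lift of $\mu$. The upper semi-continuity of $H$ thus follows from that of the entropy of $T$.

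Let $\mu=s\mu_1+(1-s)\mu_2$ with $0<s<1$, and let $\nu$ be a lift of $\mu$. The densities $\psi_i=d\mu_i/d\mu$ are $\sigma$-invariant. So $\nu_i=(\psi_i\circ\pi)\nu$ is an invariant lift of $\mu_i$, and $\nu=s\nu_1+(1-s)\nu_2$. Since entropy is affine, $h_\nu(T)\le sH(\mu_1)+(1-s)H(\mu_2)$. Hence $H$ is convex.

If $\mu$ is ergodic, then almost every ergodic component of a maximizing lift is again a lift of $\mu$. The entropies of these components are at most $H(\mu)$ and have average $H(\mu)$. So almost all of them equal $H(\mu)$.
\end{proof}

For a nonempty convex open set $U\subset\cM(\sigma)$, put $t_U=\sup_{\mu\in U}h_\mu(\sigma)$ and
$$\Theta_U(t)=\inf\{H(\mu):\ \mu\in U,\ h_\mu(\sigma)\ge t\}\qquad(0<t<t_U).$$
Since $H$ is convex and the entropy of $\sigma$ is affine, $\Theta_U$ is a finite convex function. In particular, it is continuous on $(0,t_U)$. The set $U$ contains a periodic measure, so by convexity it contains a measure of entropy $t$ for every $t\in(0,t_U)$. It follows from \eqref{eq:H} that
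\begin{equation}\label{eq:Theta}
t\le\Theta_U(t)\le t+b.
\end{equation}
We say that $U$ is \textbf{high} if $\Theta_U(t)>a$ for some $t\in(0,t_U)$. A high set contains a measure $\mu$ with $H(\mu)>a$. The whole space $\cM(\sigma)$ is high, by \eqref{eq:Theta} and the inequality $a<\log N$.

\begin{lemma}\label{shrink}
Let $U$ be high and $\delta>0$. Then there is an ergodic measure $\mu\in U$ such that $H(\mu)<a+\delta$ and every convex open set $U'$ with $\mu\in U'\subset U$ is high.
\end{lemma}

\begin{proof}
Since $b<a$, \eqref{eq:Theta} shows that $\Theta_U(t)<a$ for small $t$. As $\Theta_U$ is continuous and takes a value greater than $a$, there are $0<t_1<t_2<t_U$ with
$$\Theta_U(t_1)>a,\qquad\Theta_U(t_2)<a+\delta.$$
Choose $\mu_0\in U$ with $h_{\mu_0}(\sigma)\ge t_2$ and $H(\mu_0)<a+\delta$. The set $U\cap\{H<a+\delta\}$ is an open neighborhood of $\mu_0$. By Proposition \ref{known}(4), it contains an ergodic measure $\mu$ with $h_\mu(\sigma)>t_1$. If $U'$ is convex and open with $\mu\in U'\subset U$, then $t_1<t_{U'}$ and $\Theta_{U'}(t_1)\ge\Theta_U(t_1)>a$.
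\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
Give $\cM(\sigma)$ a compatible metric whose balls are convex. Write the set of ergodic measures as $\bigcap_{j\ge1}\cO_j$ with $\cO_j$ open. Put $U_0=\cM(\sigma)$. Given a high set $U_{j-1}$, apply Lemma \ref{shrink} with $\delta=1/j$. Let $U_j$ be an open ball of radius at most $1/j$ about the resulting ergodic measure, so small that
$$\overline{U_j}\subset U_{j-1}\cap\cO_j\cap\{H<a+1/j\}.$$
Then $U_j$ is high, and the construction continues.

The compact sets $\overline{U_j}$ have exactly one common point $\mu$. It is ergodic, and $H(\mu)\le a$. Each $U_j$ contains a measure $\mu_j$ with $H(\mu_j)>a$, and $\mu_j\to\mu$. By upper semi-continuity, $H(\mu)\ge a$. Hence $H(\mu)=a$, and Lemma \ref{Hlemma} provides an ergodic measure of $T$ with entropy $a$.
\end{proof}

\subsection{Proof of the two statements}

\begin{proof}[Proof of Theorem \ref{B}]
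Let $0<\gamma<h_m(f)/2$, let $\cU$ be a neighborhood of $m$, and take $n,N,\cV$ from Theorem \ref{A}. Let $g\in\cV$ be a $C^\infty$ diffeomorphism, with semi-horseshoe $(X,\pi)$.

The map $\nu\mapsto\bar\nu$ is continuous. By \eqref{eq:average} and Proposition \ref{known}(3), the entropy function of $T=g^n|_X$ is therefore upper semi-continuous. By Proposition \ref{known}(2) and Theorem \ref{A}(1), the assumptions of Proposition \ref{exact} hold with $b=n\gamma$.

If $\gamma<a<h_m(f)-\gamma$, then $n\gamma<na<\log N$. So there is an ergodic measure $\nu$ of $g^n|_X$ with entropy $na$. The measure $\bar\nu$ is ergodic for $g$, it has entropy $a$, and it belongs to $\cU$. This proves the second statement.

For the first statement, let $0<a<h_m(f)$, choose $0<\gamma<\min\{a,h_m(f)-a\}$, and apply the above argument to $g=f$. For $a=h_m(f)$ one takes the measure $m$ itself.
\end{proof}

\end{document}
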